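\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fd}{\mathfrak d}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\title{Blow-Up Dynamics Below Twice the Ground State Mass for the $L^2$-critical Four-Dimensional Zakharov--Kuznetsov Equation}
\author{Claude}
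\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the Zakharov--Kuznetsov equation with its original quadratic nonlinearity,
\[
\pa_tu+\pa_{x_1}(\Delta u+u^2)=0\qquad\text{on }\R^4,
\]
which is $L^2$-critical. We describe blow-up in $H^1$ without assuming that the data decay or are close to the ground state $Q$. The results cover all cylindrically symmetric solutions of mass less than $2M(Q)$, and all solutions of mass less than $\frac{3\sqrt3}4M(Q)$. If such a solution blows up, it concentrates exactly one copy of $Q$, and the remainder converges in $L^2$. Either
\[
\|\nabla u(t)\|_{L^2}\sim C(T-t)^{-1/(3-c)}
\]
with an explicit $c\in(0,2)$, or $(T-t)\|\nabla u(t)\|_{L^2}\to\infty$. The first regime is open in $H^1$. It contains every nonzero solution of non-positive energy in the above class, apart from the solitons. The proof rests on a Liouville theorem for large solutions and uses no numerical input.
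\end{abstract}

\section{Introduction}

The generalized Zakharov--Kuznetsov (ZK) equation
\[
\pa_tu+\pa_{x_1}(\Delta u+u^p)=0,\qquad x=(x_1,x')\in\R\times\R^{d-1},
\]
reduces to the generalized KdV equation when $d=1$. With $p=2$ it models ion-acoustic waves in a magnetized plasma \cite{ZK}. It is $L^2$-critical when $p=1+4/d$, so the quadratic equation is critical in dimension four. This is the case treated here:
\begin{equation}\label{ZK}
\pa_tu+\pa_{x_1}(\Delta u+u^2)=0,\qquad u(0)=u_0\in H^1(\R^4).
\end{equation}
The flow conserves the mass and the energy,
\[
M(u)=\int u^2,\qquad E(u)=\int e(u),\qquad e(u)=\tfrac12|\nabla u|^2-\tfrac13u^3 .
\]
The equation is invariant under translations, under the scaling $\la^2u(\la^3t,\la x)$, and under the reversal $u(-t,-x)$.

Let $Q$ be the positive radial solution of $-\Delta Q+Q-Q^2=0$. The solitons are $Q(x-te_1)$ and its images under the symmetries. The sharp Gagliardo--Nirenberg inequality \cite{W1} reads
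\begin{equation}\label{GN}
\tfrac13\int|u|^3\le\tfrac12\big(M(u)/M(Q)\big)^{1/2}\|\nabla u\|_{L^2}^2 .
\end{equation}
It shows that a nonzero function with $E\le0$ has mass at least $M(Q)$, with equality only for the solitons. Herr and Kinoshita \cite{HK} proved local well-posedness in $H^k(\R^4)$ for all $k>0$. We write $T$ for the maximal time of existence.

Blow-up for $L^2$-critical equations of KdV type has so far been understood only near the ground state. For $d=1$, Merle \cite{Me} proved blow-up in finite or infinite time when the energy is negative and the mass is slightly above $M(Q)$. Finite time blow-up, and then its rate, were obtained for data decaying on the right in \cite{MM2,MMR}. For $d=2$, the analogue of Merle's theorem is due to Farah, Holmer, Roudenko and Yang \cite{FHRY}. It was followed by this result.

\begin{theorem}[Bozgan--Ghoul--Masmoudi--Yang \cite{BGMY}; see also \cite{CLY}]
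Let $d=2$, $p=3$, and let $u_0=Q+\e_0$ with $\|\e_0\|_{H^1}$ small and $\int_{x_1>0}x_1^{21}\e_0^2<1$. If $E(u_0)\le0$ and $u_0$ is not a soliton, then $T<\infty$ and $\|\nabla u(t)\|_{L^2}\sim C(T-t)^{-\nu}$, with an explicit $\nu\approx0.747$.
\end{theorem}

These two-dimensional results depend on spectral properties verified by computer. For $d\ge3$, Klein, Roudenko and Stoilov \cite{KRS} derived the rate formally and studied $d=3$ numerically. In that dimension they conjecture that localized data of negative energy blow up in finite time by concentrating solitons, with no upper bound on the mass.

\section{Main Result}

\subsection{Preliminaries and Motivation}

Let $\Lambda=2+y\cdot\nabla$, and set
\begin{equation}\label{defc}
g_Q(y')=\int_\R\Lambda Q\,dy_1,\qquad
c=\frac{2\big((1-\Delta')^{-1}g_Q,g_Q\big)}{(g_Q,g_Q)}.
\end{equation}
Here $g_Q\neq0$, because $\int g_Q=-2\int Q$. Hence $0<c<2$. We call $u_0$ \emph{admissible} if one of the following holds:
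\begin{itemize}
\item[(H1)] $u_0=u_0(x_1,|x'|)$ and $M(u_0)<2M(Q)$;
\item[(H2)] $M(u_0)<\frac{3\sqrt3}4M(Q)$.
\end{itemize}

\subsection{Main Theorem}

\begin{theorem}\label{main}
Let $u_0\in H^1(\R^4)$ be admissible, and let $u$ solve \eqref{ZK}.
\begin{itemize}
\item[(a)] Suppose $T<\infty$. There are $\la(t)>0$, $x(t)\in\R^4$ and $u^*\in L^2$, with $M(u^*)=M(u_0)-M(Q)$, such that as $t\uparrow T$
\[
u(t)-\frac1{\la(t)^2}Q\Big(\frac{\cdot-x(t)}{\la(t)}\Big)\to u^*\ \text{ in }L^2,\qquad
\la(t)\|\nabla u(t)\|_{L^2}\to\|\nabla Q\|_{L^2}.
\]
Exactly one of the following holds.

\emph{(Stable Blow-up)} $\la(t)\sim\ell(T-t)^{1/(3-c)}$ for some $\ell>0$. Moreover $\frac{d}{dt}x_1\sim\la^{-2}$, and the transverse position $x'(t)$ converges.

\emph{(Fast Blow-up)} $(T-t)\|\nabla u(t)\|_{L^2}\to\infty$, and $u^*\in H^1$.
\item[(b)] If $E(u_0)\le0$ and $u_0$ is neither zero nor a soliton, then $T<\infty$ and the blow-up is stable.
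\item[(c)] If the blow-up of $u$ is stable, then so is the blow-up of every solution whose datum is close enough to $u_0$ in $H^1$, with or without symmetry.
\end{itemize}
\end{theorem}

\subsection{Detailed Comments}

\begin{itemize}
\item[(1)] The theorem is not perturbative. The bound $2M(Q)$ is the threshold at which a second bubble can appear. For the critical Schr\"odinger equation, the corresponding statements are the theorems of Merle and Rapha\"el \cite{MR} and Rapha\"el \cite{Ra}, which assume a mass slightly above that of the ground state.
\item[(2)] No decay is assumed. In dimension two, tails in front of the soliton produce every rate $(T-t)^{-\nu}$ with $\nu>\frac12$ \cite{Bo}. Here the only exponent $\nu\le1$ is $1/(3-c)$. In particular, self-similar blow-up is excluded.
\item[(3)] This exponent is the one predicted in \cite{KRS}, where $c\approx1.266$ is computed. We use only $0<c<2$.
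\item[(4)] We do not treat masses $M\ge2M(Q)$, nor nonsymmetric data with $\frac{3\sqrt3}4M(Q)\le M<2M(Q)$. The second restriction comes only from Lemma \ref{speed}. We do not claim that fast blow-up occurs.
\end{itemize}

\subsection{Outline of the Proof}

Section \ref{S:lin} proves a linear Liouville theorem for arbitrary exponentially decaying potentials. Enough of the complex characteristic variety of ZK is connected to its real part that the absence of radiation forces faster and faster decay. This mechanism is that of Kuchment and Vainberg \cite{KV} for periodic operators. It gives decay of the linearized flow in a weighted space, in the manner of Pego and Weinstein \cite{PW}. This decay replaces the numerically verified virial estimates of \cite{CMPS,FHRY,BGMY}.

Sections \ref{S:mod}--\ref{S:near} treat solutions that are close to a soliton in $\dot H^1$ only, so the remainder may have large mass. We use the profile and the formal laws $\la_s/\la=-b$, $b_s=-cb^2$ of \cite{MMR,BGMY,CLY}. Hardy's inequality in the three transverse variables controls the incoming radiation by its energy. This removes the need for decay.

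Section \ref{S:compact} shows that compact solutions of non-positive energy are solitons. Section \ref{S:end} extracts a compact solution from $u$ by minimizing the mass, in the spirit of \cite{MM1,Me,KM}, and completes the proof.

\medskip
\noindent\textbf{Notation.} We write $u_1=\pa_1u$, and $\|\cdot\|$ for the $L^2$ norm. A slab is a set $\{k<x_1<k+1\}$. Constants may depend on a fixed mass bound $M_0<2M(Q)$, and $\kappa>0$ denotes a small constant that may change from line to line.

We use four standard consequences of the contraction argument of \cite{HK} in the spaces $X^{k,b}$, $b>\frac12$.
\begin{itemize}
\item[(C1)] The local existence time depends only on $\|u_0\|_{H^1}$. On that interval $\|u(t)\|_{H^k}\lesssim\|u_0\|_{H^k}$ for $k\ge1$.
\item[(C2)] On the same interval, Kato smoothing \cite{LR} gives $\|u\|_{L^2_tH^{k+1}(S)}\lesssim\|u_0\|_{H^k}$, uniformly over slabs $S$.
\item[(C3)] If solutions are bounded in $H^1$ on an interval and their data converge weakly, then they converge weakly at each time to the solution issued from the limit.
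\item[(C4)] For $u\ne0$, the time $\int_0^t\|\nabla u\|^3dt'$ tends to infinity as $t\uparrow T$. On unit intervals of this time, $\|\nabla u\|$ changes by a bounded factor. If $T<\infty$, then $\|\nabla u(t)\|\gtrsim(T-t)^{-1/3}$.
\end{itemize}
For a weight $\phi(x_1)$, integration by parts gives
\begin{align}
\frac d{dt}\int u^2\phi&=-\int(3u_1^2+|\nabla'u|^2)\phi'+\int u^2\phi'''+\frac43\int u^3\phi',\label{kato}\\
\frac d{dt}\int e(u)\phi&=-\int\big(\tfrac12|\nabla^2u|^2+|\nabla u_1|^2\big)\phi'+\frac12\int|\nabla u|^2\phi'''\notag\\
&\qquad+O\Big(\int(u^4+u^2|\nabla^2u|)|\phi'|+u^2|u_1\phi''|\Big).\label{katoE}
\end{align}
These identities and their variants below extend from smooth solutions to $H^1$ solutions by (C1) and (C2).

\section{The Linearized Flow}\label{S:lin}

For $\xi\in\mathbb C^4$, let $\wh f(\xi)=\int e^{-i\xi\cdot y}f\,dy$. On $\{\im\xi=\eta\}$ this is the Fourier transform of $e^{\eta\cdot y}f$. Set
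\[
\sigma(\xi)=\xi_1(1+\xi\cdot\xi),\quad Z_\tau=\{\sigma=\tau\},\quad T(K)=\{\im\xi\in K\},\quad \nu=\big(\tfrac12,\tfrac{\sqrt3}2,0,0\big).
\]

\subsection{The Characteristic Variety}

\begin{lemma}\label{geom}
Let $\tau\in\R$.
\begin{itemize}
\item[(a)] If $\tau\ne0$, then $Z_\tau$ is smooth, and there is $r_\tau>1$ with the following property. If $r'\le r_\tau$ and $r>r'$, each point of $Z_\tau\cap T(B_{r'})$ is joined to a real point of $Z_\tau$ by a path in $Z_\tau\cap T(B_r)$.
\item[(b)] For real $\xi^\perp\perp\nu$, the cubic $\zeta\mapsto\sigma(\zeta\nu+\xi^\perp)-\tau$ has one real root and two conjugate roots with $|\im\zeta|\ge1$. For $h_0>1$, the set $\{\xi\in Z_\tau:\im\xi=h\nu,\ 0<h<h_0\}$ is connected and contains a point with $h=1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume $\tau>0$. The critical values of $\sigma$ are $0$ and $\pm2i/(3\sqrt3)$, so $Z_\tau$ is smooth. On $Z_\tau$ we have $1+\xi\cdot\xi=\tau/\xi_1$.

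Let $\xi$ be a critical point of $|\im\xi|^2$ on $Z_\tau$, with $\eta=\im\xi\neq0$. Then $\nabla\sigma$ is a complex multiple of $\eta$, that is,
\[
\xi+\frac\tau{2\xi_1^2}e_1=z\eta\quad\text{for some }z\in\mathbb C .
\]
If $\eta'=0$, then $\xi'=0$ and $|\eta|^2=1+\frac34k^2$, where $k$ is the real root of $k^3+k=\tau$. If $\eta'\ne0$, then $\im z=1$, so $\xi_1^2$ is real. There are two cases.
\begin{itemize}
\item If $\xi_1$ is real, then $\xi_1^3=-\tau/2$ and $|\eta|^2\ge1+\xi_1^2$.
\item If $\xi_1=i\eta_1$, then $\re z=-\tau/(2\eta_1^3)$. The equation of $Z_\tau$ gives $|\eta'|^2=\eta_1^2$ and $|\eta|^2=1+\tau^2/|\eta|^4$.
\end{itemize}
So there is $r_\tau>1$ such that no critical point has $0<|\eta|<r_\tau$.

On a bounded component of $Z_\tau\cap T(B_{r'})$, the function $|\im\xi|^2$ attains its minimum. The minimum point is therefore real. An unbounded component contains points with $\re\xi'$ arbitrarily large. At such points $\xi_1=k(\xi')$, the unique small root of the cubic. This root is continuous in $\xi'$, tends to $0$ as $|\re\xi'|\to\infty$, and is real for real $\xi'$. Shrinking $\im\xi'$ linearly to zero gives the path.

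(b) We use the change of variables of \cite{GH}. Write $\xi^\perp=(\frac{\sqrt3}2\rho,-\frac12\rho,\xi'')$, $z=\zeta+\rho/\sqrt3$, $w=2\rho/\sqrt3$ and $m^2=1+|\xi''|^2$. Then
\[
2\sigma=z^3+m^2z+w^3+m^2w .
\]
For fixed $\tau$, the real root $z_0$ and $\xi''$ parametrize $\xi^\perp$ continuously. The other roots are $-z_0/2\pm ih$, where $h^2=1+|\xi''|^2+\frac34z_0^2$. Thus the set in question is parametrized by an ellipsoid.
\end{proof}

\subsection{A Linear Liouville Theorem}

\begin{theorem}\label{liouville}
Let $V,W$ be smooth on $\R\times\R^4$, and let all their $y$-derivatives be $O(e^{-\delta|y|})$ uniformly in $t$, for some $\delta>0$. Assume that
\[
W_t=\pa_1(1-\Delta-V)W,
\]
and that $VW$ is the time derivative of a function in $L^\infty_tL^1_y$. Then $W=0$.
\end{theorem}

\begin{proof}
Put $g=VW$. Let $K\ni0$ be an open convex set such that $e^{\eta\cdot y}g$ is bounded in the Schwartz class, uniformly in $t$, for each $\eta\in K$. For $\xi\in T(K)$ with $\im\sigma(\xi)\ne0$, let $a(t,\xi)$ be the unique bounded solution of
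\[
a_t=i\sigma a-i\xi_1\wh g .
\]
It is given by Duhamel's formula from $t=-\infty$ or $t=+\infty$, according to the sign of $\im\sigma$. It is holomorphic in $\xi$, equals $\wh W$ for small $\im\xi$, and satisfies
\begin{equation}\label{abound}
|\im\sigma|\,|a(t,\xi)|\le\sup_{t'}|\xi_1\wh g(t',\xi)| .
\end{equation}
Fix $t$. Call a point of $T(K)$ \emph{regular} if $a(t,\cdot)$ extends holomorphically near it. All real points are regular. We need three facts.

(i) \emph{For real $\tau\ne0$, the regular points form an open and closed subset of $Z_\tau\cap T(K)$.} Use local holomorphic coordinates $(\sigma,\zeta)$ on a polydisc. By \eqref{abound}, the jump of $a$ across $\im\sigma=0$ is a distribution in $\re\sigma$ that depends holomorphically on $\zeta$. If it vanishes on an interval around $\tau$ for an open set of $\zeta$, it vanishes there for all $\zeta$. Then $a$ extends across.

(ii) \emph{Suppose that on a complex line $\sigma$ has a simple zero, and that the nearby points of the line are regular. Then the restriction of $a$ to the line is holomorphic at this zero.} By \eqref{abound} it has at most a simple pole. The residue is a multiple of the limit, as $\epsilon\downarrow0$, of $\epsilon\int_0^\infty e^{-\epsilon t'}\wh g(t-t',\xi)\,dt'$. These means form a locally bounded family of holomorphic functions on $T(K)$. They tend to $0$ for real $\xi$, since $g$ is the derivative of a bounded function. By Montel's theorem they tend to $0$ locally uniformly.

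(iii) \emph{If $a$ is holomorphic on a disc $\{\xi+\zeta e:|\zeta|\le r\}$, with $e=e_1$ or $e=\nu$, then $|a(t,\xi)|\lesssim_r\sup|\xi_1\wh g|$, the supremum being over the disc and over time.} Indeed, $\log|a|$ is subharmonic. On the disc, $\im\sigma$ is a real cubic polynomial with a fixed nonzero leading part. So the mean of $\log|\im\sigma|$ is bounded below, and we apply \eqref{abound}.

\textbf{Step 1: Decay at every rate less than one.} Take $K=B_r$ and $r_1=\min(r,1)$. By Lemma \ref{geom}(a) and (i), all points of $T(B_{r_1})$ with $\sigma\ne0$ are regular. In $T(B_1)$ we have $1+\xi\cdot\xi\neq0$, so the zeros of $\sigma$ are simple in the direction $e_1$. By (ii) and (iii), $a$ is holomorphic on $T(B_{r_1})$ and rapidly decreasing in $\re\xi$, uniformly in $t$.

Hence $e^{\eta\cdot y}W\in L^\infty_tH^\infty$ for $|\eta|<r_1$, and $r$ can be replaced by $r_1+\delta$. After finitely many steps we may take $K=B_{1+\delta}$.

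\textbf{Step 2: Decay at every rate in the direction $\nu$.} Suppose that $e^{h\nu\cdot y}W\in L^\infty_tH^\infty$ for $0\le h<h_0$, where $h_0\ge1$. Then we can choose $K$ to contain $B_{1+\delta}$ and $[0,h_0+\delta)\nu$.

Let $\tau\ne0$. Since $r_\tau>1$, the points of $Z_\tau$ with $\im\xi=\nu$ are regular. By Lemma \ref{geom}(b) and (i), so are those with $\im\xi=h\nu$, $0<h<h_0+\delta$. By (ii) and (iii), $a(t,\zeta\nu+\xi^\perp)$ is holomorphic and rapidly decreasing for $0\le\im\zeta<h_0+\delta$. So $h_0$ can be increased by $\delta$, and all $h\ge0$ are allowed.

The same holds after the reflection $y_2\mapsto-y_2$. Therefore $e^{hy_1}W\in L^\infty_tH^\infty$ for all $h\ge0$.

\textbf{Step 3: A Carleman estimate.} Let $f_t-\pa_1(1-\Delta)f=\pa_1g_1+g_2$, where the functions have compact support in time and decay as in Step 2. We claim that, for $h\ge1$,
\begin{equation}\label{carleman}
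\|\langle y_1\rangle^{-1}e^{hy_1}f\|_{L^2_{t,y}}\lesssim h^{-1}\sum_{j=1,2}\|\langle y_1\rangle e^{hy_1}g_j\|_{L^2_{t,y}} .
\end{equation}
Take the Fourier transform in $(t,y')$, and put $m^2=1+|\xi'|^2$. The roots of $k^3+m^2k=\tau$ are $k_0\in\R$ and $k_\pm=-k_0/2\pm ih_+$, with $h_+^2=m^2+\frac34k_0^2$. In the partial fraction expansions of $\xi_1/(\sigma-\tau)$ and $1/(\sigma-\tau)$, all coefficients are $O(1/h_+)$.

On $\im\xi_1=h$, the multiplier $(\xi_1-k_j)^{-1}$ has a kernel bounded by $e^{-|h-\im k_j||y_1|}$. So its norm between the two weighted spaces is $\lesssim\min(1,|h-\im k_j|^{-1})$. Multiplied by $1/h_+$, this is $\lesssim1/h$, and \eqref{carleman} follows.

Apply \eqref{carleman} to $f=\chi(\epsilon t)W$, with a cutoff $\chi$ such that $\chi(0)=1$. Then $g_1=-Vf$ is absorbed for large $h$, and $g_2=\epsilon\chi'(\epsilon t)W$ has weighted norm $O_h(\epsilon^{1/2})$. Letting $\epsilon\to0$ gives $W=0$.
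\end{proof}

\subsection{The Profile $P$ and Weighted Decay}

Let $L=1-\Delta-2Q$. We recall from \cite{W2,Kw} that $\ker L=\operatorname{span}\{\pa_jQ\}$ and that $L\ge0$ on $Q^\perp$. Also $L\Lambda Q=-2Q$ and $(\Lambda Q,Q)=0$.

The profile is constructed as in \cite{BGMY}. Let $G=\int_{y_1}^\infty(1-\Delta)^{-1}\Lambda Q$, so that $LG=\int_{y_1}^\infty\Lambda Q-2QG$. This identity shows that $QG\perp\ker L$. Let $\widetilde P$ be a decaying solution of $L\widetilde P=-2QG$, and put $P=\widetilde P-G$. Adding an element of $\ker L$, we obtain
\[
LP=-\int_{y_1}^\infty\Lambda Q,\qquad \pa_1LP=\Lambda Q,\qquad(P,\nabla Q)=0 .
\]
The function $P_1$ decays exponentially in all directions. The functions $Q,P,\Lambda Q,\Lambda P$ and their derivatives are $O(\Theta)$, where $\Theta=e^{-(y_1^++|y'|)/2}$.

As $y_1\to-\infty$, we have $LP\to-g_Q$ and $P\to-(1-\Delta')^{-1}g_Q$. Using also $2Q_1P=LP_1-\Lambda Q$, we get
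\begin{equation}\label{PQ}
\begin{aligned}
(P,Q)&=-\tfrac12(LP,\pa_1LP)=\tfrac14\|g_Q\|^2,\\
-(P,\Lambda Q)-(P^2,Q_1)&=-\tfrac12\int\pa_1(P\,LP)=c\,(P,Q).
\end{aligned}
\end{equation}

Set $a=\frac1{16}$, $\cL=e^{ay_1}\pa_1Le^{-ay_1}$, $\mathcal K=\operatorname{span}\{P,\Lambda Q,\pa_jQ\}$ and $\mathcal Z=\{Q,\Lambda Q,\pa_jQ\}$. The pairing matrix between $\mathcal K$ and $\mathcal Z$ is triangular and invertible.

\begin{proposition}\label{linear}
Let $w\in C_sL^2\cap L^2_sH^1$ solve $w_s=\cL w+k+g$ on $[s_0,s_1]$, with $k(s)\in e^{ay_1}\mathcal K$. Then
\[
\int_{s_0}^{s_1}\|w\|_{H^1}^2\lesssim\|w(s_0)\|^2+\int_{s_0}^{s_1}\Big(\|g\|_{H^{-1}}^2+\sum_{Z\in\mathcal Z}(w,e^{-ay_1}Z)^2\Big).
\]
\end{proposition}

\begin{proof}
Write $\cL=\cL_0-2(\pa_1-a)Q$. The symbol of $\cL_0$ has real part $-a(3\xi_1^2+|\xi'|^2+1-a^2)$. So $e^{s\cL_0}$ decays exponentially and gains one derivative at the cost of $s^{-1/2}$. By Duhamel's formula, $e^{s\cL}-e^{s\cL_0}$ is compact.

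By the theory of quasi-compact semigroups \cite[Section V.3]{EN}, the spectrum of $\cL$ in $\{\re\mu\ge0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. Moreover $e^{s\cL}$ decays exponentially on the complementary invariant subspace.

Let $\pa_1Lf=\mu f$, with $\re\mu\ge0$ and $e^{ay_1}f\in L^2$. Then $e^{ay_1}f\in H^\infty$, and $F=2Qf$ decays exponentially in all directions. On $\im\xi=ae_1$ we have $(\sigma+i\mu)\wh f=\xi_1\wh F$.

\textbf{Step 1: $\re\mu>0$.} Shifting the contour to $\R^4$ gives $f\in H^\infty$. The equation then gives $(f,Q)=0$ and $(Lf,f)=0$. Since $L\ge0$ on $Q^\perp$, it follows that $Lf\in\mathbb CQ$. Hence $f\in\mathbb CQ_1$, and so $\mu f=0$ and $f=0$.

\textbf{Step 2: $\mu=i\tau$, $\tau\ne0$.} We follow Agmon \cite{Ag}. The contour can be moved to $\im\xi=te_1$ for any $t\in(0,a]$. The number $\int F\bar f=2\int Q|f|^2$ is real. On the other hand, by Plancherel's formula, its imaginary part is a nonzero multiple of
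\[
\int_{\R^3}\frac{k\,|\wh F(k,\xi')|^2}{3k^2+1+|\xi'|^2}\,d\xi',
\]
where $k=k(\xi')$ is the real root of $\sigma=\tau$. This root has the sign of $\tau$, so $\wh F=0$ on $Z_\tau\cap\R^4$.

By Lemma \ref{geom}(a), $\wh F=0$ on $Z_\tau\cap T(B_r)$ for small $r$. Thus $\xi_1\wh F/(\sigma-\tau)$ is holomorphic there, and it is rapidly decreasing by the argument of fact (iii). So $f$ decays exponentially, and Theorem \ref{liouville} applied to $W=e^{i\tau t}f$ gives $f=0$.

\textbf{Step 3: $\mu=0$.} Here $Lf=0$, and shifting the contour gives $f\in\ker L$. Next suppose $\pa_1Lf\in\mathcal K$. After subtracting multiples of $\Lambda Q$ and $P$ from $f$, we have $\pa_1Lf=\beta P+\gamma\cdot\nabla'Q$. Pairing with $Q$ gives $\beta=0$. Then $Lf=-\int_{y_1}^\infty\gamma\cdot\nabla'Q$. Pairing this with $\gamma\cdot\nabla'Q$ gives $\int\gamma\cdot\nabla'Q\,dy_1\equiv0$, so $\gamma=0$. The generalized kernel of $\cL$ is therefore $e^{ay_1}\mathcal K$.

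\textbf{Step 4: Conclusion.} Let $\Pi$ be the spectral projection with kernel $e^{ay_1}\mathcal K$. It is bounded on $H^{\pm1}$, because the generalized eigenfunctions of $\cL$ and $\cL^*$ lie in $H^\infty$. We have $(\Pi w)_s=\cL\Pi w+\Pi g$.

Let $w_0$ solve the same problem with $\cL_0$ in place of $\cL$. The energy estimate bounds $w_0$ in $L^2_sH^1$. The difference $\Pi w-w_0$ has the source $(\cL-\cL_0)w_0\in L^2_sL^2$. So exponential decay bounds $\Pi w-\Pi w_0$ in $L^2_sL^2$. The energy estimate then bounds $\Pi w$ in $L^2_sH^1$. Finally, the pairings with $\mathcal Z$ control $w-\Pi w$.
\end{proof}

\section{Modulation Equation}\label{S:mod}

No symmetry is used in Sections \ref{S:mod}--\ref{S:near}. For small $\delta>0$, define
\[
\dist(u)=\inf_{\la,x}\|\nabla(\la^2u(\la\cdot+x)-Q)\|,\qquad
\cT=\{u\in H^1:\ M(u)\le M_0,\ \dist(u)<\delta^2\}.
\]
Let $u$ be a solution with values in $\cT$. The implicit function theorem in $\dot H^1$ gives unique $C^1$ parameters $\la,x,b$ such that
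\[
\la^2u(t,\la y+x)=Q+z,\qquad z=bP+\e,\qquad \e\perp\mathcal Z,\qquad\|\nabla z\|\approx\dist(u).
\]
Explicitly, $b=(z,Q)/(P,Q)$, and $z$ is orthogonal to $\nabla Q$ and to $\Lambda Q-\frac{(P,\Lambda Q)}{(P,Q)}Q$. Hence $\la$ and $b$ are unchanged by the reversal.

Let $\Omega=e^{-(\langle y_1\rangle+\langle y'\rangle)/4}$, and set
\[
n^2=\int\e^2\Omega,\qquad N^2=\int(\e^2+|\nabla\e|^2)\Omega .
\]
By Hardy's inequality, $|b|+N\lesssim\|\nabla z\|\lesssim\delta^2$. On each slab, $\|z\|^2_{L^2(S)}\lesssim\|z\|\|\nabla z\|$, so $\|\e\|_{H^1(S)}\lesssim\delta$.

The conservation laws read
\[
M(z)=M(u)-M(Q)-2(P,Q)b,\qquad \la^2E(u)=-(P,Q)b+E(z)-\int Qz^2 .
\]
So $M(z)$ stays below a fixed number less than $M(Q)$. By \eqref{GN},
\begin{equation}\label{EN}
\kappa\|\nabla z\|^2\le(P,Q)b+\la^2E(u)+C(n^2+b^2),\qquad \la^2|E(u)|\lesssim\|\nabla z\| .
\end{equation}

Put $ds=dt/\la^3$, $\theta=\la_s/\la$ and $q=x_s/\la-e_1$. The equation for $\e$ is
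\begin{equation}\label{eps}
\e_s=\pa_1L\e+\big[(\theta+b)\Lambda Q+q\cdot\nabla Q-b_sP\big]+\theta\Lambda z+q\cdot\nabla z-\pa_1(z^2).
\end{equation}

\begin{lemma}
We have
\begin{equation}\label{mod}
|\theta+b|+|q|+|b_s|\lesssim n+b^2,\qquad|b_s+cb^2|\lesssim|b|n+n^2+|b|^3 .
\end{equation}
\end{lemma}

\begin{proof}
Pair \eqref{eps} with $\mathcal Z$ and move all derivatives onto the test functions. This gives a linear system for $(\theta+b,q,b_s)$. Its matrix is an $O(\delta)$ perturbation of an invertible one, and its right side is $O(n+b^2)$.

The pairing with $Q$ is exactly $b_s(P,Q)=(z^2,Q_1)-\theta b(P,\Lambda Q)$. The second estimate follows from the first and \eqref{PQ}.
\end{proof}

In particular,
\begin{equation}\label{Beq}
\Big(\frac b{\la^2}\Big)_s=(2-c)\frac{b^2}{\la^2}+O\Big(\frac{|b|N+N^2+|b|^3}{\la^2}\Big).
\end{equation}

\section{Energy Estimates}\label{S:energy}

\subsection{Weights and Norms}

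We choose $\vartheta\le a$ small, then $R$ large, and then $\delta$ small. Until Proposition \ref{key}, constants do not depend on $\vartheta$ and $R$ unless indicated. Let
\[
\psi(y_1)=\big(1+e^{-(y_1-R)/4}\big)^{-1},\qquad \rho(y')=e^{1-\langle\vartheta y'\rangle}.
\]
Then $\psi'\approx e^{-|y_1-R|/4}$, $|\psi^{(k)}|\lesssim\psi'$ for $k\ge1$, $|\psi'''|\le\psi'/16$, and $\psi^2/\psi'=4e^{(y_1-R)/4}$. Define
\[
\cM=\int\e^2\psi',\quad \cD=\int|\nabla\e|^2\psi',\quad \cA=\int\e^2\rho^2\psi',\quad \cE=\int|\nabla\e|^2\psi,
\]
\[
Y^2=\int_{y_1<R+1}(\e^2+|\nabla\e|^2)e^{2ay_1}\rho^2,\qquad \cS=e^{-R/4}(N^2+b^4).
\]
Hardy's inequality in $y'\in\R^3$ gives the second bound in
\begin{equation}\label{hardy}
\cA\le\cM,\qquad\cA\lesssim_\vartheta\cD,\qquad N^2\lesssim Y^2+\cA+\cD .
\end{equation}
Also $\cM=-2\int\e\e_1\psi\lesssim\cE^{1/2}$.

Let $m(y_1)=\int\e^2dy'$, so that $m\lesssim\delta^2$. In $\R^3$ we have $\int\e^4dy'\lesssim\|\nabla'\e\|^2\|\e\|_{L^3}^2$ and $\int|\e|^3dy'\lesssim\|\nabla'\e\|^{3/2}m^{3/4}$. The trace theorem bounds the $L^3$ norm of each slice by $C\delta$. Hence, for any $\eta>0$ and $j=2,3$,
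\begin{equation}\label{slab}
\int\e^4\psi'\lesssim\delta^2\cD,\qquad
\int m^j\psi'dy_1\lesssim\cM^j+\delta\cD,\qquad
\int|\e|^3\psi'\le\eta\cD+C_\eta(\cM^3+\delta\cD).
\end{equation}
For the middle inequality, let $\bar\e=\int\e\psi'dy_1$. Then $m^{1/2}\le\cM^{1/2}+\|\e(y_1)-\bar\e\|$. Poincar\'e's inequality for the probability density $\psi'$ gives $\int\|\e(y_1)-\bar\e\|^2\psi'\lesssim\cD$.

\subsection{The Mixed Energy Functional}

The remainder has large mass, so its localized energy need not be positive. We correct it by setting
\[
\cF=\int e(\e)\psi+C_1\cM^2+b^4 .
\]

\begin{lemma}\label{monot}
For a suitable $C_1$, we have $\cF\approx\cE+\cM^2+b^4$ and
\begin{align}
\Big(\int\e^2\psi\Big)_s+\kappa(\cM+\cD)&\le C\cS,\label{m0}\\
\la^2\big(\cF/\la^2\big)_s+\kappa\cD&\le C(\cM\cF+\cS),\label{m1}\\
|(n^2)_s|&\lesssim N^2+|b|N .\label{m2}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Step 1: Coercivity.} Write $\psi=\int\psi'(k)1_{y_1>k}\,dk$. For $k\ge-1/|b|$ we have $\|\e\|_{L^2(y_1>k)}\le\|z\|+C|b|^{1/2}$, so Lemma \ref{half} applies on $\{y_1>k\}$. The other values of $k$ contribute $O(e^{-1/(8|b|)})$ to $\int|\e|^3\psi$. With \eqref{slab},
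\[
\tfrac13\int|\e|^3\psi\le(\tfrac12-\kappa)\cE+C(\cM^2+\delta\cD)+\tfrac12b^4 .
\]
Since $\cD\le\cE$, the equivalence follows.

\textbf{Step 2: The source and the drift.} Rewrite \eqref{eps} as
\[
\e_s=\pa_1(\e-\Delta\e-\e^2)+\theta\Lambda\e+q\cdot\nabla\e+H .
\]
By \eqref{mod}, $|H|\lesssim\Theta(n+b^2+|\e|+|\nabla\e|)$. Since $\Theta^2e^{y_1/4}\lesssim\Omega$, this gives $\int H^2\psi^2/\psi'\lesssim\cS$.

The transport terms produce the factor $\beta=1+q_1+\theta y_1$. It lies in $[\frac12,2]$ unless $|y_1|\ge1/(4|\theta|)$. In that region $\psi'$ is exponentially small, and the terms below containing $\beta$ contribute $O_R(\theta^6)$. This is at most $\cS$ when $\delta$ is small.

\textbf{Step 3: The mass.} For $\phi=\psi$ or $\phi=\psi'$, the identity \eqref{kato} becomes
\begin{equation}\label{katoeps}
\Big(\int\e^2\phi\Big)_s=-\int(3\e_1^2+|\nabla'\e|^2)\phi'+\int\e^2(\phi'''-\beta\phi')+\frac43\int\e^3\phi'+2\int H\e\phi .
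\end{equation}
With $\phi=\psi$, Cauchy--Schwarz and \eqref{slab} give \eqref{m0}.

With $\phi=\psi'$, integrate the second integral by parts. It equals $\theta\cM+2\int\e\e_1(\beta\psi'-\psi''')$. Hence
\[
|\cM_s-\theta\cM|\lesssim\cD+\cM^{1/2}(\cD+\cS)^{1/2}+\cS .
\]
Since $\cM\lesssim\delta^2$, it follows that
\[
\la^2(\cM^2/\la^2)_s\le(\eta+C\delta)\cD+C_\eta(\cM^3+\cS).
\]

\textbf{Step 4: The energy.} The quantity $\la^2\big(\la^{-2}\int e(\e)\psi\big)_s$ equals the right side of \eqref{katoE}, with $u=\e$ and $\phi=\psi$, plus
\[
-\int\beta\,e(\e)\psi'-\int H\big((\Delta\e+\e^2)\psi+\e_1\psi'\big).
\]
The leading terms are at most $-\frac12\int|\nabla^2\e|^2\psi'-(\frac14-\frac1{32})\cD$. By \eqref{slab} and Step 2, the others are bounded by a small multiple of these plus $C(\cM^3+\cS)$.

Finally, $\la^2(b^4/\la^2)_s=O(\delta(b^4+n^2))$ by \eqref{mod}. Adding the three parts and using $\cM^2\lesssim\cF$ gives \eqref{m1}.

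\textbf{Step 5: The local norm.} Compute as in \eqref{katoeps} with the weight $\Omega$, whose derivatives are $O(\Omega)$. The scaling term is $\lesssim|\theta|\int|y|\e^2\Omega\lesssim|\theta|n$. All other terms are $\lesssim N^2+b^2n$. This gives \eqref{m2}.
\end{proof}

\subsection{Control Near the Soliton}

\begin{lemma}\label{local}
For $j\in\{0,2\}$ and $s_0<s_1$,
\[
\int_{s_0}^{s_1}\frac{Y^2+N^2}{\la^j}\lesssim\frac{Y^2}{\la^j}(s_0)+\int_{s_0}^{s_1}\frac{b^4+e^{2aR}(\cA+\cD)}{\la^j}.
\]
\end{lemma}

\begin{proof}
Let $\chi(y_1)$ equal $1$ for $y_1\le R$ and $0$ for $y_1\ge R+1$. Put $w=e^{ay_1}\rho\chi\e$ and $X^2=e^{2aR}(\cA+\cD)$. Then $Y+N\lesssim\|w\|_{H^1}+X$.

Let $k$ be the bracket in \eqref{eps}. Then $w_s=\cL w+e^{ay_1}k+g$, where
\[
e^{-ay_1}g=-[\pa_1L,\rho\chi]\e+(\rho\chi-1)k+\rho\chi\big(\theta\Lambda z+q\cdot\nabla z-\pa_1(z^2)\big).
\]
We estimate the contributions to $\|g\|_{H^{-1}}$. Here $o(1)$ refers to $\vartheta\to0$ and $R\to\infty$.
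\begin{itemize}
\item The commutator has order two. Its coefficients are $O(\vartheta\rho)$, apart from terms supported in $\{R\le y_1\le R+1\}$. It contributes $O(\vartheta Y+X)$.
\item The second term contributes $o(1)(n+b^2)$, by \eqref{mod}.
\item The term $\theta\Lambda\e$ contributes at most $C|\theta|\,\|\langle y\rangle e^{ay_1}\rho\e\|_{L^2(y_1<R+1)}$. Splitting at $|y|=|\theta|^{-1/2}$ bounds this by $C|\theta|^{1/2}Y+O_{R,\vartheta}(|\theta|^3)$.
\item The remaining terms contribute $O(b^2+\delta(Y+n))$. For $\e^2$ we use $H^1\subset L^4$ on unit cubes.
\end{itemize}
Since $\e\perp\mathcal Z$, we also have $(w,e^{-ay_1}Z)=o(1)n$ for $Z\in\mathcal Z$.

Apply Proposition \ref{linear} to $\la^{-j/2}w$. The extra term $-\frac j2\theta w$ is $O(\delta Y)$. All small multiples of $Y+N$ are then absorbed.
\end{proof}

Set $\fd=\cF+Y^2$. By Hardy's inequality, $n^2\lesssim_{\vartheta}\fd\lesssim_{R,\vartheta}\|\nabla z\|^2$.

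\begin{proposition}\label{key}
If $u$ stays in $\cT$ on $[s_0,s]$, then $\int_{s_0}^s(b^2+N^2)\lesssim1$ and
\begin{equation}\label{keyeq}
\frac{\cF}{\la^2}(s)+\int_{s_0}^s\frac{Y^2+N^2}{\la^2}\lesssim\frac{\fd}{\la^2}(s_0)+\int_{s_0}^s\frac{b^4}{\la^2}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{m0}, $\int(\cM+\cD)\lesssim1+\int\cS$. Insert this in Lemma \ref{local} with $j=0$, using $\cA\le\cM$. Since $e^{2aR}e^{-R/4}=e^{-R/8}$, we get $\int N^2\lesssim e^{2aR}+\int b^4$.

By \eqref{mod}, $\int b^2\lesssim\delta+\int N^2$. Hence $\int(b^2+N^2)\lesssim e^{2aR}$, and so $\int\cM\lesssim1$ uniformly in $R$.

Gronwall's lemma applied to \eqref{m1} now gives
\[
\frac\cF{\la^2}(s)+\int\frac\cD{\la^2}\lesssim\frac\cF{\la^2}(s_0)+e^{-R/4}\int\frac{N^2+b^4}{\la^2}.
\]
Insert this in Lemma \ref{local} with $j=2$, using $\cA\lesssim_\vartheta\cD$. For large $R$ the term in $N^2$ is absorbed.
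\end{proof}

From now on $\vartheta$ and $R$ are fixed.

\section{Rigidity Near the Soliton}\label{S:near}

\begin{proposition}[Trapping]\label{trap}
There are $\eta_0,\delta_0>0$ with the following property. Suppose that at some time $s_0$,
\begin{equation}\label{entry}
\|\nabla z\|<\delta_0,\qquad b>0,\qquad\fd<\eta_0b .
\end{equation}
Then $u$ stays in $\cT$, $T<\infty$, and $b\lesssim b(s_0)$. The parameters obey the laws of stable blow-up, and $\|\nabla z\|^2\lesssim\la^c$. Moreover $b/\la^2\to\infty$ and $\liminf\fd/b=0$.
\end{proposition}

\begin{proof}
\textbf{Step 1: The solution stays in the tube.} As long as $u\in\cT$, set
\[
Z(s)=\frac b{\la^2}(s_0)+\int_{s_0}^s\frac{b^2}{\la^2},\qquad\cN(s)=\int_{s_0}^s\frac{N^2}{\la^2}.
\]
By \eqref{keyeq}, $\cN\lesssim(\eta_0+\delta)Z$. By \eqref{Beq}, $b/\la^2\approx Z$ if $\eta_0$ and $\delta$ are small. Thus $b>0$ and $b\,ds\approx dZ/Z$. By \eqref{m2}, $n^2\lesssim b$.

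Integration by parts gives
\[
\int_{s_0}^s\frac{N^2}b\approx\int_{s_0}^s\frac{d\cN}Z\lesssim(\eta_0+\delta)\Big(1+\log\frac{Z(s)}{Z(s_0)}\Big).
\]
By \eqref{mod}, $(\log b)_s\le-\frac c2b+CN^2/b$. Therefore
\begin{equation}\label{bdecay}
b(s)\lesssim b(s_0)\big(Z(s)/Z(s_0)\big)^{-\kappa}.
\end{equation}
Also $\la^2\approx b/Z\lesssim\la(s_0)^2$. Now \eqref{EN} gives $\|\nabla z\|^2\lesssim\delta_0$. If $\delta_0\ll\delta^4$, then $u$ stays in $\cT$, and $s$ ranges over $[s_0,\infty)$ by (C4).

\textbf{Step 2: Asymptotics.} If $Z$ were bounded, then $b$ and $N^2/b$ would be integrable. The inequality $(\log b)_s\ge-Cb-CN^2/b$ would then bound $b$ from below, a contradiction. So $Z\to\infty$ and $\la\to0$.

By \eqref{bdecay}, $\int b^4/\la^2=\int b^2dZ\lesssim Z^{\gamma_0}$ for some $\gamma_0<1$. So the left side of \eqref{keyeq} is $O(Z^{\gamma_0})$. Hence $\cF/b\to0$ and $\liminf Y^2/b^2=0$, which gives $\liminf\fd/b=0$.

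Fix $\gamma\in(\gamma_0,1)$. Since $dZ\approx\la^2Z^2ds$,
\[
\int^\infty N\,ds\le\Big(\int Z^{-\gamma}d\cN\Big)^{1/2}\Big(\int\la^2Z^\gamma ds\Big)^{1/2}<\infty,\qquad
\int^\infty\frac{N^2}b\,ds<\infty .
\]
By \eqref{mod}, the functions $(\log(b/\la^c))_s$, $\theta+b$ and $q$ are integrable. So $b/\la^c\to\ell'\in(0,\infty)$.

Put $\tilde\la=\la\exp\int_s^\infty(\theta+b)$. Then $\tilde\la\sim\la$ and $\tilde\la_s=-b\tilde\la$, so $(\tilde\la^{3-c})_t\to-(3-c)\ell'$. This proves that $T<\infty$ and gives the law for $\la$. The laws for $x$ follow from $x_s=\la(e_1+q)$, and the bound on $\nabla z$ from \eqref{EN}.
\end{proof}

\begin{proposition}\label{dich}
Suppose that $u(t)\in\cT$ for all $t\in[0,T)$.
\begin{itemize}
\item[(i)] If $T<\infty$, then either \eqref{entry} holds at some time, or $(T-t)/\la\to\infty$ and $\|\nabla z\|\lesssim\la$.
\item[(ii)] If $E(u)\le0$, then either \eqref{entry} holds at some time, or $u$ is a soliton.
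\end{itemize}
\end{proposition}

\begin{proof}
By Proposition \ref{key}, $b^2+n^2$ is integrable on $[0,\infty)$. Its derivative is bounded, so $b,n\to0$. In both cases \eqref{EN} gives $\|\nabla z\|\to0$. Let $Z=\int_0^sb^2/\la^2$.

\textbf{Case 1: $Z\to\infty$.} The left side of \eqref{keyeq} is $o(Z)$, and \eqref{Beq} gives $b/\la^2\sim(2-c)Z$. Thus $\cF/b\to0$ and $\liminf Y^2/b^2=0$. So \eqref{entry} holds at some time.

\textbf{Case 2: $Z$ is bounded.} Then $(b^2+N^2)/\la^2$ is integrable. By \eqref{Beq} and \eqref{m2}, $b/\la^2$ converges and $n^2/\la^2\to0$. By \eqref{EN}, $\|\nabla z\|\lesssim\la$.

Moreover $(1/\la)_s\in L^2$. Given $\eta>0$ and $s$ large, we therefore have $\la\ge\la(s)/2$ on $[s,s+(\eta\la(s))^{-2}]$. So $T-t\ge\la/(8\eta^2)$. This proves (i).

Assume now that $E(u)\le0$. If $\int\la^2ds$ were finite, Cauchy--Schwarz would give $\theta\in L^1$. Then $\la$ would have a positive limit, which is absurd. Since $\int(b/\la^2)^2\la^2ds<\infty$, it follows that $b/\la^2\to0$. By \eqref{EN}, $E(u)=0$ and $\|\nabla z\|/\la\to0$.

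We denote with a check the quantities attached to the reversed solution. It has the same $\la$ and $b$, and $\check\fd/\la^2\to0$ as $s\to\infty$. Apply \eqref{keyeq} and \eqref{Beq} to it, starting from a time that tends to infinity. With $\check Z(s)=\int_s^\infty b^2/\la^2$, we obtain
\[
\frac{\check\cF}{\la^2}(s)+\int_s^\infty\frac{\check Y^2+\check N^2}{\la^2}\lesssim\check Z(s)\sup_{s'\ge s}b(s')^2,\qquad\frac b{\la^2}(s)\approx\check Z(s).
\]
If $\check Z(s)=0$ for some $s$, then $b=\check n=0$ afterwards. By \eqref{EN}, $z=0$, and $u$ is a soliton.

Otherwise $b>0$ at all times, and $\check\fd/b\to0$ along a sequence $s_j\to\infty$. Proposition \ref{trap}, applied to the reversed solution at $s_j$, gives $b(0)\lesssim b(s_j)\to0$. This contradicts $b(0)>0$.
\end{proof}

\section{Rigidity of Compact Solutions}\label{S:compact}

\subsection{The One-Bubble Property}

\begin{lemma}\label{one}
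Let $v_n$ be bounded in $H^1$, with $M(v_n)\le M_0$ and $\limsup E(v_n)\le0$.
\begin{itemize}
\item[(i)] If $\inf\|\nabla v_n\|>0$, then a subsequence of translates converges weakly to some $\varphi\ne0$ with $E(\varphi)\le0$. For cylindrically symmetric $v_n$, translations in $x_1$ suffice.
\item[(ii)] If $v_n\rightharpoonup\varphi\ne0$ and $E(\varphi)\le0$, then
\[
\limsup\|\nabla(v_n-\varphi)\|^2\lesssim|E(\varphi)|\lesssim\|\nabla\varphi\|^2 .
\]
\item[(iii)] In the situation of (ii), let $v_n(t)$ and $w(t)$ be the solutions with data $v_n$ and $\varphi$. On each compact subinterval of the lifespan of $w$, the $v_n(t)$ exist for large $n$, are bounded in $H^1$, and converge weakly to $w(t)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Use the profile decomposition of \cite{HKe}. Along a subsequence, there are weak limits $\varphi_j$ of translates such that $\sum\|\nabla\varphi_j\|^2\le\liminf\|\nabla v_n\|^2$ and $\int v_n^3\to\sum\int\varphi_j^3$. Since $\int v_n^3\gtrsim1$, the $\varphi_j$ are not all zero. Since $\sum E(\varphi_j)\le0$, some nonzero $\varphi_j$ has non-positive energy, and hence mass at least $M(Q)$. In the symmetric case, an unbounded transverse translation would produce two such profiles, which the mass bound forbids.

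(ii) The mass and the energy decouple. So $v_n-\varphi$ has mass at most $M_0-M(Q)+o(1)<M(Q)$, and energy at most $|E(\varphi)|+o(1)$. Apply \eqref{GN}.

(iii) Let $K$ be large, and suppose that $\|\nabla v_n(t)\|$ first reaches $K$ at times $t_n\to t_*$ in the subinterval. By (C3), $v_n(t_n)\rightharpoonup w(t_*)$. Then (ii) gives $K\lesssim\|\nabla w(t_*)\|$, which is false for large $K$.
\end{proof}

Let $w\ne0$ be a solution with $E(w)\le0$, considered on its whole lifespan. In this section we put $\la(t)=\|\nabla w(t)\|^{-1}$ and $ds=dt/\la^3$, so that $s$ ranges over $\R$.

We call $w$ \emph{compact} if, for some $x(t)$, the functions $\la^2w(t,\la\cdot+x(t))$ form a precompact subset of $L^2$. They are then precompact in $L^3$ as well. By Lemma \ref{one}(iii), $x$ moves by $O(\la)$ on unit $s$-intervals. So we may assume that $x$ is locally Lipschitz, with $|x_s|\lesssim\la$. In the symmetric case we take $x'=0$.

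\begin{theorem}\label{rigid}
A compact solution with admissible data is a soliton.
\end{theorem}

By Lemma \ref{one}, rescaled translates of $w$ at any sequence of times have a subsequence converging to a compact solution. The limit has the same mass, and its scale is comparable to the limit of the scales. It suffices to show that one such limit is a soliton, for then $M(w)=M(Q)$. As in \cite{KTV}, we first select a convenient limit.

\begin{lemma}\label{select}
Up to the symmetries, some limit of $w$ is of one of two types:
\begin{itemize}
\item[(A)] $\la\le1$ on the whole lifespan;
\item[(B)] the lifespan is $(-\infty,0)$, $\la(t)\approx|t|^{1/3}$ and $|x(t)|\lesssim\la(t)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $l=\log\la$. Suppose that for every $S$ there is $s$ such that $l\le l(s)+1$ on $[s-S,s+S]$. Then a limit along these times is of type (A).

Otherwise there is $S$ such that every $s$ lies within $S$ of a time at which $l$ exceeds $l(s)+1$. Iterate this until the chain leaves a given interval $[s_1,s_2]\ni s$. By (C4),
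\begin{equation}\label{convex}
l(s)\le\max(l(s_1),l(s_2))+C-\min(s-s_1,s_2-s)/S .
\end{equation}
So $l$ is unbounded above. After a reversal, we may assume it is unbounded as $s\to-\infty$. Then \eqref{convex} with $s_2=0$ shows first that $l(s_1)\to\infty$ as $s_1\to-\infty$. It shows next that $l(s)\le l(s_1)+C-(s-s_1)/S$, when $s_1$ is very negative and $0\le s-s_1\le|s|$.

A limit as $s\to-\infty$ therefore satisfies $\la(s')\lesssim\la(s)e^{-\kappa(s'-s)}$ for all $s<s'$. Integrating $dt=\la^3ds$ and $|dx|\lesssim\la\,ds$ gives (B).
\end{proof}

\subsection{Exclusion of the Self-Similar Case}

Suppose that $w$ is of type (B). Put $G(t,x')=\int w^2dx_1\ge0$.

\textbf{Step 1: Regularity.} We claim that
\begin{equation}\label{H2}
\int_{2t}^t\|\nabla^2w\|^2dt'\lesssim\la(t)^{-1}.
\end{equation}
By scaling we may take $t=-1$. Let $K$ be large. The region $|x_1|\le2K$ is covered by (C2).

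For $X\ge2K$, compactness shows that the mass in $\{|x_1|>X/8\}$ is small for $-(X/K)^3\le t'<0$. At $t'=-(X/K)^3$ we have $\|\nabla w\|\lesssim1/X$. So Lemma \ref{ext} gives
\[
\int_{-2}^{-1}\int_{X<x_1<2X}|\nabla^2w|^2\lesssim1/X .
\]

On the left, use \eqref{kato} with bounded nonincreasing weights $\phi\ge0$ supported in $\{x_1<-X/8\}$. Choose them so that $\phi'=-1$ on an arbitrarily long interval ending at $-X/4$, with $|\phi'''|+|(\sqrt{|\phi'|})'|^2\lesssim X^{-2}$. The cubic term is absorbed as in \eqref{cubic}, and $\int w^2\phi\to0$ as $t'\to0$. Hence
\[
\int_{t'}^0\int_{x_1<-X/4}|\nabla w|^2\lesssim|t'|X^{-2}.
\]
So there is a time near $0$ at which $\|\nabla w\|_{L^2(x_1<-X/4)}\lesssim1/X$. Lemma \ref{ext} for the reversed solution then gives the bound $1/X$ on $\{-2X<x_1<-X\}$. Summing over dyadic $X$ proves \eqref{H2}.

The space $H^2(\R^3)$ embeds in the algebra of functions with $\langle\xi'\rangle^{1/4}\wh f\in L^1$. Applying this on each slice, and summing \eqref{H2} over dyadic times, we obtain
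\begin{equation}\label{wiener}
\int_{-\infty}^t\int|\xi'|^{1/4}|\wh{w^2}(t',k,\xi')|\,d\xi'dt'\lesssim\la(t)^{-1/4},\qquad\text{uniformly in }k\in\R .
\end{equation}

\textbf{Step 2: The trace on the axis.} We have $\wh w(t)\to0$ in $L^2_{\rm loc}$ as $t\to0$. We also have $\wh w(t)\to0$ in $L^2(|\xi|>r)$ as $t\to-\infty$, for each $r>0$. So Duhamel's formula holds from either end of the lifespan, with no linear term.

Let $\xi=(k,\xi')$, $\omega=k|\xi|^2$ and $\Gamma=e^{-|\xi'|^2/r^2}$. Use the future for $\Gamma\wh w$ and the past for $(1-\Gamma)\wh w$:
\begin{align*}
\Psi(t,k):=\frac1{ik}\int\wh w(t,k,\xi')\,d\xi'
&=\int_t^0\!\!\int e^{i\omega(t-t')}\,\wh{w^2}\,\Gamma\,d\xi'dt'\\
&\quad-\int_{-\infty}^t\!\int e^{i\omega(t-t')}\,\wh{w^2}\,(1-\Gamma)\,d\xi'dt' .
\end{align*}
The first term is $O((r\la)^3)$, because $|\wh{w^2}|\le M(w)$. The second is $O((r\la)^{-1/4})$ by \eqref{wiener}. Both are continuous in $k$. This defines $\Psi(t,0)$, independently of $r$.

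Taking $r=1/\la(t)$ shows that $|\Psi|\lesssim1$. It also shows that
\begin{equation}\label{equi}
\Psi(t,k)-\Psi(t,0)\to0\quad\text{as }k\la(t)\to0,\ \text{ uniformly in }t .
\end{equation}
Indeed, after scaling to $t=-1$, \eqref{wiener} and the Gaussian factor reduce both integrals to bounded sets of $(t',\xi')$. On such sets the integrands converge uniformly as $k\to0$, since the mass is tight.

Letting $r\to\infty$ instead, we find
\[
\Psi(t,0)=c_0\lim_{r\to\infty}\int_t^0\!\!\int G(t',x')\,r^3e^{-r^2|x'|^2/4}\,dx'dt',\qquad c_0>0 .
\]
For $|t'|\le\kappa r^{-3}$, at least half of the mass lies in $\{|x'|\le1/r\}$. These times alone give $\Psi(t,0)\gtrsim1$.

The same formula shows that $\Psi(t_1,0)-\Psi(t_2,0)$ is a fixed positive multiple of $\int_{t_1}^{t_2}G(t',0)\,dt'$. Since $\Psi$ is bounded, $G(\cdot,0)$ is integrable on $(-\infty,-1)$. So $\la(t_n)^3G(t_n,0)\to0$ along some sequence $t_n\to-\infty$.

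However, Plancherel's formula in $x_1$ and \eqref{equi} give, for almost every $t$,
\[
G(t,0)\approx\int k^2|\Psi(t,k)|^2dk\gtrsim\la(t)^{-3}.
\]
This contradiction excludes type (B).

\subsection{The Case of Bounded Scale}

Let $w$ be of type (A).

\begin{lemma}\label{speed}
For $s_1<s_2$, we have $x_1(s_2)-x_1(s_1)\ge\kappa\int_{s_1}^{s_2}\la\,ds-C$.
\end{lemma}

\begin{proof}
Put $A=\|w_1\|^2$ and $B=\|\nabla'w\|^2$. Since $E(w)\le0$, we have $\frac23\int w^3\ge A+B=\la^{-2}$.

Let $\phi$ be bounded, with $0\le\phi'\le1$ and $\phi'=1$ on $[-1,1]$. Set $I=\int K\phi\big(\frac{x_1-x_1(t)}K\big)w^2$. By \eqref{kato} and compactness,
\begin{equation}\label{Ieq}
I_t\ge-3A-B+\frac43\int w^3-M(w)\frac{dx_1}{dt}-o(1)\la^{-2},\qquad|I|\lesssim K .
\end{equation}
Here $o(1)\to0$ as $K\to\infty$, uniformly in time.

\textbf{Case (H2).} Applying \eqref{GN} after a dilation in $x_1$ gives
\[
A+B\le\tfrac23\int w^3\le4\big(M(w)/M(Q)\big)^{1/2}A^{1/4}(B/3)^{3/4}.
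\]
For $A\ge B$ this would force $M(w)\ge\frac{3\sqrt3}4M(Q)$. Hence $A\le(1-\kappa)B$. So $-3A-B+\frac43\int w^3\ge B-A\gtrsim\la^{-2}$, and we integrate \eqref{Ieq}.

\textbf{Case (H1).} We add a truncated transverse virial, of the kind used for the Kadomtsev--Petviashvili equation in \cite{TF}. Let $p(x')=K^2p_0(x'/K)$. Here $p_0$ is radial, equals $|x'|^2/2$ near the origin, has bounded derivatives of positive order, and satisfies $0\le\nabla^2p_0\le\mathrm{Id}$.

Let $\chi_K=K^{-1}\chi(\cdot/K)$ be an even mollifier in $x_1$, and put $\phi_K=\chi_K*\chi_K$. Let $k$ be the odd, compactly supported function with $k'=\delta_0-\phi_K$. Define
\[
D=\nabla p\cdot\nabla'+\tfrac12\Delta p,\qquad J=(w,k*Dw).
\]
The operator $k*D$ is symmetric, and $|J|\lesssim K^2/\la$. With $E'=-\Delta w-w^2$, we have
\[
J_t=-2(E',Dw)+2(E',\phi_K*Dw).
\]
The first term equals
\[
-2\int\nabla^2p(\nabla'w,\nabla'w)+\frac12\int w^2\Delta^2p+\frac13\int w^3\Delta p\ \ge\ -2B+\int w^3-o(1)\la^{-2}.
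\]
The linear part of the second term is the same quadratic form with the opposite sign, evaluated on $\chi_K*w$. So it is at least $-CK^{-2}$.

For the nonlinear part, let $G=\int w^2dx_1$. The symmetry gives $|x'|^2G\lesssim\|w\|\|\nabla w\|$, so $\||x'|G\|^2\lesssim\la^{-1}$. Also $\|G\|^2\lesssim\la^{-3}$. Hence
\[
|(w^2,\phi_K*Dw)|\lesssim\|\phi_K\|_{L^2(\R)}\big(\||x'|G\|\,\|\nabla w\|+\|G\|\big)\lesssim K^{-1/2}\la^{-3/2}.
\]
Adding \eqref{Ieq}, we find that for a large fixed $K$,
\[
(I+J)_t+M(w)\frac{dx_1}{dt}\ge-6E(w)+\frac13\int w^3-o(1)\la^{-2}\ge\frac14\la^{-2}.
\]

This proves the lemma on any interval where $\la\ge\frac12$ at both endpoints. By scaling, it holds with error $C\mu$ on any interval where $\la\le\mu$ throughout and $\la\ge\mu/2$ at the endpoints.

Split a general interval at a maximum $\mu$ of $\la$. On each side, cut at the farthest times where $\la\ge2^{-j}\mu$, for $j=1,2,\dots$. Each piece is of the above form, and the errors sum to $O(\mu)$.
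\end{proof}

\textbf{Step 1: Exponential decay.} We use the monotonicity argument of \cite{MM1}, in oblique directions as in \cite{CMPS}. Let $X(s)=\frac\kappa2\int_0^s\la$, with $\kappa$ from Lemma \ref{speed}. Then $X_t\ge\kappa/2$.

Let $\mathbf n=(1,\mathbf n')$, with $|\mathbf n'|$ small. Since $|x_s|\lesssim\la$, the quantity $\mathbf n\cdot x(s)$ increases by at least $\frac32$ times the increase of $X$, up to a constant. Fix $s_0$ and $r>0$, and let $\gamma$ be small. For $s\le s_0$, define
\[
I(s)=\int w^2\phi,\qquad\phi=\Phi\big(\mathbf n\cdot(x-x(s_0))-r+X(s_0)-X(s)\big),\qquad\Phi(y)=\frac1{1+e^{-\gamma y}}.
\]
As in \eqref{kato},
\[
I_t\le-\int\big(\tfrac12|\nabla w|^2+\tfrac\kappa4w^2\big)\Phi'+\frac43\int|w|^3\Phi' .
\]
Outside a large fixed ball around $x(s)$ the mass is small. So that part of the cubic term is absorbed, by \eqref{cubic}. Inside the ball it is
\[
\lesssim\la^{-2}e^{-\gamma r}e^{-\gamma(X(s_0)-X(s))/2},
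\]
whose integral in $t$ is $O(e^{-\gamma r})$.

As $s\to-\infty$, either $X\to-\infty$ or $\la\to0$. In both cases compactness gives $\limsup I\lesssim e^{-\gamma r}$. Thus $I(s_0)\lesssim e^{-\gamma r}$. The reversal gives the same estimate for $-\mathbf n$. Using finitely many directions, we obtain, for some $\gamma'>0$,
\begin{equation}\label{expdecay}
\sup_t\int w^2e^{\gamma'|x-x(t)|}<\infty .
\end{equation}

\textbf{Step 2: Constant speed.} By \eqref{expdecay} and the equation, $m_0=\int w$ is constant. Because the nonlinearity is quadratic, we also have $\frac d{dt}\int xw=M(w)e_1$. Hence
\begin{equation}\label{center}
m_0\,x(t)+\int(x-x(t))w=M(w)te_1+\text{const}.
\end{equation}
The integral in \eqref{center} is bounded. Along any sequence with $\la\to0$, compactness and \eqref{expdecay} give $\int(1+|x-x(t)|)|w|\to0$.

Suppose that $m_0=0$. Then \eqref{center} shows that the lifespan is bounded, so $\la\to0$ at both ends. The right side of \eqref{center} then vanishes at both ends, which is impossible.

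So $m_0\ne0$, and as in \cite{Me} this bounds $\la$ from below. Thus $w$ is global and bounded in $H^1$, and $x(t)=vte_1+O(1)$. Lemma \ref{speed} gives $v>0$. We rescale so that $v=1$.

\textbf{Step 3: Conclusion.} Let $U(t,y)=w(t,y+te_1)$, and suppose that $U$ is bounded in $H^k$, with $k\ge1$. Interpolate on each slab between (C2) and \eqref{expdecay}, and sum. This bounds $U$ in $L^2_tH^{k+1/2}$ on unit time intervals. By (C1), $U$ is bounded in $H^{k+1/2}$.

Thus all derivatives of $U$ are bounded. By \eqref{expdecay} they decay exponentially, uniformly in time.

Theorem \ref{liouville} applies with $W=U_t$ and $V=2U$, since $VW=(U^2)_t$. So $U_t=0$, and $U=(1-\Delta)^{-1}U^2>0$. By \cite{GNN,Kw}, $U$ is a translate of $Q$. This proves Theorem \ref{rigid}.\qed

\section{Proof of the Main Theorem}\label{S:end}

Let $u_0\ne0$ be admissible, and assume that $E(u_0)\le0$ or $T<\infty$.

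\textbf{Step 1: Convergence to a soliton along a sequence.} Call $\varphi$ a \emph{bubble} if $\varphi\ne0$, $E(\varphi)\le0$, and $\varphi$ is the weak $H^1$ limit of $\la_n^2u(t_n,\la_n\cdot+x_n)$ for some $t_n\uparrow T$. Under (H1) we require $x_n'=0$. Such sequences have $\limsup E\le0$, so Lemma \ref{one} applies to them.

Bubbles exist by Lemma \ref{one}(i). By Lemma \ref{one}(iii) and (C4), the flow maps bubbles to bubbles. By Lemma \ref{one}(ii) and a diagonal argument, a nonzero weak limit of bubbles with non-positive energy is a bubble.

Take a sequence of bubbles with unit gradient norm whose masses tend to the infimum. Lemma \ref{one}(i) produces a bubble of minimal mass. Let $w$ be the solution issued from it.

Any sequence of normalized functions $\la^2w(t_n,\la\cdot)$ has translates converging weakly, along a subsequence, to a bubble. By minimality no mass is lost, so the convergence is strong in $L^2$. Thus $w$ is compact, and it is a soliton by Theorem \ref{rigid}. Since its energy is zero, Lemma \ref{one}(ii) gives
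\[
\liminf_{t\uparrow T}\dist(u(t))=0 .
\]

\textbf{Step 2: Convergence at all times.} Suppose that $\limsup\dist(u(t))>\delta_1$, where $0<\delta_1\ll\delta^2$. Choose $t_n<t_n'$, both tending to $T$, such that
\[
\dist(u(t_n))=\delta_1,\qquad\dist(u)\le\delta_1\text{ on }[t_n,t_n'],\qquad\dist(u(t_n'))\to0 .
\]
Rescale and translate $u$ at time $t_n$. By Lemma \ref{one}, we obtain solutions $v_n$ converging weakly to a solution $w$ issued from a bubble. This $w$ is not a soliton, since otherwise Lemma \ref{one}(ii) would give $\dist(u(t_n))\to0$.

If the rescaled times $t_n'$ accumulated inside the lifespan of $w$, then $w$ would be a soliton. So they do not, and $\dist(w(t))\le\delta_1$ on the whole forward lifespan of $w$.

By Propositions \ref{dich}(ii) and \ref{trap}, $w$ satisfies $\|\nabla z\|\to0$, $b/\la^2\to\infty$ and $\liminf\fd/b=0$. Fix a late time $t$ at which $\fd/b$ is very small. The orthogonality conditions are weakly continuous, so the parameters of $v_n(t)$ converge to those of $w(t)$. By Lemma \ref{one}(ii) and Hardy's inequality,
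\[
\limsup\fd_n\lesssim\fd+\la^2|E(w)|,\qquad\limsup\|\nabla z_n\|^2\lesssim\|\nabla z\|^2+\la^2|E(w)| .
\]
Since $\la^2\ll b$, condition \eqref{entry} holds for $v_n$ when $n$ is large. It therefore holds for $u$ at some time. Proposition \ref{trap} then gives $\dist(u(t))\to0$, a contradiction.

\textbf{Step 3: The rates.} By Step 2, $u(t)\in\cT$ for $t$ near $T$, and $\|\nabla z\|\to0$. Propositions \ref{dich} and \ref{trap} give (b) and the alternative in (a). The two cases exclude each other because $1/(3-c)<1$.

In the stable case, \eqref{entry} holds at some time. This is an open condition in $H^1$, so continuity of the flow and Proposition \ref{trap} give (c).

\textbf{Step 4: The limit $u^*$.} Let $T<\infty$, and set $\tilde u=u-\la^{-2}Q((\cdot-x)/\la)$. Then $M(\tilde u)\to M(u_0)-M(Q)$.

In the fast case $\|\nabla\tilde u\|$ is bounded. In the stable case $\|\nabla\tilde u\|^2\lesssim\la^{c-2}$. In both cases $\|\nabla\tilde u(t)\|=o((T-t)^{-1/3})$. Choose $K=K(t)$ with
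\[
\|\nabla\tilde u(t)\|\ll K\ll(T-t)^{-1/3},
\]
and let $\Pi_K$ be the Fourier projection onto $|\xi|\le K$. The equation and the mass bound give $\|\Pi_Ku_t\|\lesssim K^3$. For $t'\ge t$, the projection of the soliton part has norm $O((K\la(t'))^2)=o(1)$, by (C4).

Hence, uniformly in $t'\in[t,T)$ as $t\uparrow T$,
\[
\Pi_K\tilde u(t')=\Pi_K\tilde u(t)+o(1)=\tilde u(t)+o(1)\quad\text{in }L^2 .
\]
Since $\|\tilde u(t')\|=\|\tilde u(t)\|+o(1)$, the high-frequency part of $\tilde u(t')$ is also $o(1)$. So $\tilde u(t)$ converges in $L^2$. In the fast case its limit lies in $H^1$. This completes the proof of Theorem \ref{main}.\qed

\appendix
\section{Weighted Inequalities}

H\"older's and Sobolev's inequalities give, for any set $\mathcal O$ and weight $\phi\ge0$,
\begin{equation}\label{cubic}
\int_{\mathcal O}|w|^3\phi\lesssim\|w\|_{L^2(\mathcal O)}\int\big(|\nabla w|^2\phi+w^2|\nabla\sqrt\phi|^2\big).
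\end{equation}

\begin{lemma}\label{half}
Let $M_1<M(Q)$. There are $\kappa,C>0$ such that every $f\in H^1(\{y_1>0\})$ with $\int f^2\le M_1$ satisfies
\[
\frac13\int|f|^3\le\Big(\frac12-\kappa\Big)\int|\nabla f|^2+Cm^2,\qquad m=\int f(0,y')^2dy' .
\]
\end{lemma}

\begin{proof}
The inequality is invariant under the $L^2$ scaling, so we may assume $\|\nabla f\|=1$. Then $\|f\|_{L^4}\lesssim1$ and $\int|f|^3\lesssim1$. It therefore suffices to treat small $m$.

Given $\eta>0$, choose a logarithmic cutoff $\chi(y_1)\in[0,1]$ that vanishes near $0$, equals $1$ for $y_1\ge\eta$, and satisfies $|\chi'|\le\eta/y_1$. Hardy's inequality for $f-f(0,\cdot)$ gives
\[
\|\nabla(\chi f)\|\le1+2\eta+C_\eta m^{1/2}.
\]
The mass of $f$ in $\{y_1<\eta\}$ is $O(\eta^2+m)$. So this layer contributes $O(\eta+m^{1/2})$ to $\int|f|^3$. Apply \eqref{GN} to $\chi f$, choosing first $\eta$ and then $m$ small.
\end{proof}

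\begin{lemma}\label{ext}
There is $\eta>0$ with the following property. Suppose a solution satisfies $\|w(t)\|_{L^2(x_1>X/4)}\le\eta$ on $[t_0,t_1]$, where $t_1-t_0\le X^3$. Then
\[
\int_{t_0}^{t_1}\int_{X<x_1<2X}|\nabla^2w|^2\lesssim X\|\nabla w(t_0)\|^2_{L^2(x_1>X/4)}+X^{-1}.
\]
\end{lemma}

\begin{proof}
By scaling, let $X=1$. Take $\chi_1,\chi_2\in C_c^\infty((\frac14,3))$ with $\chi_2=1$ on $[1,2]$ and $\chi_1=1$ on the support of $\chi_2$. Put $\phi_j=\int_0^{x_1}\chi_j^4$.

By \eqref{kato} and \eqref{cubic}, $\iint|\nabla w|^2\chi_1^4\lesssim1$. Sobolev's inequality and an integration by parts give
\[
\int w^4\chi_2^4\lesssim\|\nabla(w\chi_2)\|^4\lesssim\eta^2\Big(\int|\nabla^2w|^2\chi_2^4+\int|\nabla w|^2\chi_1^4+1\Big).
\]
So \eqref{katoE} yields
\[
\frac d{dt}\int e(w)\phi_2+\frac14\int|\nabla^2w|^2\chi_2^4\le C\Big(\int|\nabla w|^2\chi_1^4+1\Big).
\]
Finally, \eqref{cubic} gives $-C\le\int e(w)\phi_2\le C\int_{x_1>1/4}|\nabla w|^2+C$. Integrate in time.
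\end{proof}

\end{document}
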